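\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,lmodern,enumerate,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\bDM}{\mathbf{DM}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Perf}{Perf}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}

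\title{Affine vanishing and the motivic $t$-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the motivic homology of every smooth affine variety injects into its $\ell$-adic homology in degrees at least the dimension. We prove that the motivic $t$-structure then exists modulo motives with zero cohomology, and that in characteristic zero the standard conjectures hold. This hypothesis together with conservativity is equivalent to the existence of the motivic $t$-structure. So is the simplicity of the unit motive in the heart of the $t$-structure generated by affine varieties. The existence of the motivic $t$-structure depends only on the characteristic of the field, and not on $\ell$. The main tool is a criterion for a $t$-structure generated by dualizable objects to restrict to compact objects.
\end{abstract}
\maketitle

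\section{Introduction}

\subsection{} Any set of compact objects in a compactly generated triangulated category generates a $t$-structure. The difficult question is whether the truncations of a compact object are again compact. For relative $1$-motives such a $t$-structure was defined by Pepin Lehalleur \cite{PL}, following work over a field in \cite{Org, BVK, Ayo11}. Vaish \cite{Vai} proved by punctual gluing that it restricts to compact objects; see \cite{Rui} for integral coefficients. These arguments rest on an explicit description of the heart over a field, by Deligne's $1$-motives.

We study the same question for the whole category $DM(k)$ of geometric motives with rational coefficients, where no such description is available. Let $k$ be a perfect field and $\ell$ a prime invertible in $k$. Let $r$ be the geometric $\ell$-adic realization and write $H^i(M)=H^i(rM)$. We say that \emph{the motivic $t$-structure exists} if
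\[
	\{M\mid H^i(M)=0\text{ for }i>0\},\qquad \{M\mid H^i(M)=0\text{ for }i\le 0\}
\]
is a $t$-structure on $DM(k)$. This agrees with the formulation in \cite[1.2, 1.3]{Bei12}.

\subsection{} For Tate motives, Levine \cite{Lev} showed that the existence of this $t$-structure is equivalent to a vanishing statement, the Beilinson--Soul\'e conjecture. For all motives the classical sufficient condition is due to Hanamura \cite{Han} (see also \cite[\S 4.1]{Bon15}). Besides a vanishing conjecture it assumes the standard conjectures and Murre's conjectures, which supply the algebraic cycles from which the truncations are built. Conversely, Beilinson \cite{Bei12} showed that the motivic $t$-structure implies the conservativity of $r$ and, in characteristic zero, the standard conjectures.

We show that Levine's criterion extends to all motives, and that the standard conjectures are then a conclusion. The vanishing statement is the motivic form of Artin's theorem on affine varieties.

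\begin{definition*}
\emph{Affine vanishing} holds over $k$ if, for every smooth affine $k$-variety $U$ of dimension $d$ and every $n\in\Z$, the map from motivic homology to $\ell$-adic homology
\[
	H_i(U,\Q(n))\longrightarrow H_i(U_{\bar k},\Q_\ell)(-n)
\]
is injective for $i\ge d$.
\end{definition*}

For $i>d$ the target is zero. For $U=\Spec k$ the condition is the Beilinson--Soul\'e conjecture for $k$. For the complement of a hyperplane section it contains the weak Lefschetz conjecture for motivic cohomology. The vanishing for $i>d$ is discussed by Bondarko \cite{Bon07}, who notes that it follows from the usual motivic conjectures. We go in the opposite direction.

\begin{theorem*}[See \ref{app:modacyclic} and \ref{app:standard}]
Assume affine vanishing over $k$.
\begin{enumerate}[i.]
	\item The motivic $t$-structure exists on the idempotent completion of the quotient of $DM(k)$ by the motives with zero cohomology.
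	\item If $k$ has characteristic zero, Grothendieck's standard conjectures hold for all smooth projective varieties over $k$.
\end{enumerate}
\end{theorem*}

\subsection{} Let $t_\aff$ be the $t$-structure on the category $\bDM(k)$ of all motives which is generated by the objects $h(U)(n)[\dim U]$. Here $U$ is smooth and affine, $h(U)$ is its cohomological motive, and $n\in\Z$. This $t$-structure exists unconditionally and its definition involves no realization.

\begin{theorem*}[See \ref{app:criteria}]
The following are equivalent.
\begin{enumerate}[i.]
	\item The motivic $t$-structure exists on $DM(k)$.
	\item The functor $r$ is conservative and affine vanishing holds over $k$.
	\item The unit motive is a simple object of the heart of $t_\aff$.
	\item Over a field of the same characteristic and of infinite transcendence degree, $r$ is faithful on the motives which have cohomology only in degree zero.
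\end{enumerate}
These conditions depend only on the characteristic of $k$, and not on $\ell$. When they hold, $t_\aff$ restricts to compact objects and its restriction is the motivic $t$-structure.
\end{theorem*}

Thus, over $\C$, if cohomology is faithful on the expected heart then that category is abelian and is the heart of a $t$-structure. By gluing, the conditions over the prime fields give the motivic $t$-structure over a base \ref{app:base}. In particular, if the Nori realization is faithful over $\Q$, then it is an equivalence over every variety of characteristic zero \ref{app:faithful}.

We prove neither affine vanishing nor conservativity (for the latter see \cite{Ayo17}). Both remain open, and so does the existence of the motivic $t$-structure.

\subsection{} Levine's argument uses that the Tate objects span a semisimple category. To get a semisimple category of generators in general one needs the standard conjectures. Our main abstract result replaces semisimplicity by rigidity.

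\begin{theorem*}[See \ref{main:theorem}]
Let $D$ be a $\Q$-linear rigid tensor triangulated category with a realization $r$, as in \ref{pre:setting}. Suppose that $D$ is generated by a class of objects $a$ with cohomology in degree zero, containing the unit and stable under tensor products and duals, such that $\Hom(1,a[i])\to H^i(a)$ is injective for $i\le 0$. Then $r$ defines a bounded $t$-structure on the idempotent completion of $D/\ker r$.
\end{theorem*}

The point is to show that the cokernel of a map $f$ between generators, taken in the heart of a large $t$-structure, is compact. By Cramer's rule, $f$ splits after tensoring with the morphism $u:1\to w$ formed by its minors of size equal to its rank. The fibre of $u$ has only odd cohomology, so one of its symmetric powers is acyclic. This allows compactness to descend along $u$.

Several ingredients are borrowed. The device that splits $u$ in \ref{main:nilpotent} is Deligne's \cite[\S 7]{Del90}. Descent along a map with tensor nilpotent fibre is as in \cite[\S 3]{Mat}. The torsion objects of \ref{main:torsion} and the frame algebra in \ref{app:size} are modelled on O'Sullivan's work on additive tensor categories \cite{OS05, OS20}. Our generators of $DM(k)$ are instances of the good pairs of Beilinson \cite{Bei87} and Nori.

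\subsection*{Outline} In \S\ref{sec:prelims} we fix the setting and introduce admissible subcategories. In \S\ref{sec:main} we prove the abstract result \ref{main:theorem}. \S\ref{sec:motives} recalls what we need about motives and constructs the generators. The applications are in \S\ref{sec:applications}: the $t$-structure modulo acyclic motives in \S\ref{sec:modacyclic}, the standard conjectures in \S\ref{sec:standard}, the equivalent criteria in \S\ref{sec:criteria}, and the relative case in \S\ref{sec:base}. The last two do not use \S\ref{sec:standard}.

\section{$t$-structures and realizations}\label{sec:prelims}

\begin{para}\label{pre:setting}
Let $\T$ be a compactly generated $\Q$-linear tensor triangulated category, with $\otimes$ commuting with direct sums. We assume that the compact objects are exactly the dualizable objects, and let $D$ be their category. We write $1$ for the unit and $x^\vee$ for the dual. For an object $y$ and a morphism $u$ we write $y\otimes u$ for $\mathrm{id}_y\otimes u$. The category $D$ is idempotent complete, so it has Schur functors $S_\lambda$, in particular $\Sym^n$ and $\Lambda^n$. A class of objects \emph{generates} $D$ if it lies in no proper thick subcategory.

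We fix a \emph{realization} $r$, that is, a tensor triangulated functor from $D$ to finite dimensional graded vector spaces over a field of characteristic zero. We put $H^i(x)=H^i(rx)$ and call $x$ \emph{acyclic} if $rx=0$. We say that \emph{$r$ defines a $t$-structure} if
\[
	D^{\le 0}=\{x\mid H^i(x)=0\text{ for }i>0\},\qquad D^{>0}=\{x\mid H^i(x)=0\text{ for }i\le 0\}
\]
is a $t$-structure. In that case $r$ is conservative, since $D^{\le 0}\cap D^{>0}=0$. The $t$-structure is bounded, and $r$ is exact and faithful on its heart.
\end{para}

\begin{para}\label{pre:standard}
We use three standard facts.
\begin{enumerate}[i.]
	\item A set $G$ of compact objects generates a $t$-structure $t_G$ on $\T$ \cite[Theorem A.1]{AJS}. Its negative part $\T^{\le 0}$ is the closure of $G$ under $[1]$, extensions and direct sums. An object $y$ lies in $\T^{>0}$ if and only if $\Hom(g[j],y)=0$ for all $g\in G$ and $j\ge 0$.
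	\item A homological functor $H$ from $D$ to vector spaces extends uniquely to a homological functor on $\T$ commuting with direct sums. The extension is $y\mapsto\varinjlim H(x)$, taken over the maps $x\to y$ with $x\in D$ \cite[\S 2]{Kra}.
	\item Let $J\subset D$ be a thick tensor ideal. The quotient of $\T$ by the localizing subcategory generated by $J$ is again as in \ref{pre:setting}. Its category $D_J$ of compact objects is the idempotent completion of $D/J$ \cite{Nee}. The thick ideals of $D_J$ correspond to the thick ideals of $D$ containing $J$, with the same quotients up to summands \cite[\S 3]{Bal}.
\end{enumerate}
If $J$ consists of acyclic objects then $r$ factors through $D_J$. We write $\overline D$ for $D_J$ when $J$ is the ideal of all acyclic objects.
\end{para}

\begin{definition}
An object $x\in D$ is \emph{detected} if $H^i(x)=0$ for $i<0$ and the map $\Hom(1,x[i])\to H^i(x)$ is injective for $i\le 0$.

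A strictly full additive subcategory $A\subset D$ is \emph{admissible} if it contains $1$, is stable under tensor products, duals and summands, and consists of detected objects.
\end{definition}

\begin{lemma}\label{pre:detected}
Detected objects are stable under summands, extensions and $[-1]$. The closure of an admissible subcategory under extensions and summands is admissible.
\end{lemma}
\begin{proof}
In the first claim only injectivity in degree $0$ for an extension $x'\to x\to x''\to$ needs an argument. Let $\alpha:1\to x$ satisfy $r\alpha=0$. Its composite to $x''$ is zero, so it lifts to $\alpha':1\to x'$. The map $H^0(x')\to H^0(x)$ is injective because $H^{-1}(x'')=0$. Hence $r\alpha'=0$, and $\alpha'=0$. The second claim follows, since tensor products and duals preserve distinguished triangles.
\end{proof}

\begin{lemma}\label{pre:admissible}
Let $A$ be admissible.
\begin{enumerate}[i.]
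	\item Objects of $A$ have cohomology only in degree $0$, and $r$ is faithful on $A$. In particular $\Lambda^{e+1}a=0$ for $a\in A$ and $e=\dim ra$.
	\item The category $A$ lies in the heart of $t_A$, and $-\otimes a$ is $t$-exact for every $a\in A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $a$ and $a^\vee$ have no negative cohomology, and $\Hom(a,b[i])=\Hom(1,a^\vee\otimes b[i])$. This gives (i) and the first half of (ii). The functor $-\otimes a$ preserves the generators, so it is right $t$-exact. Its left adjoint $-\otimes a^\vee$ is also right $t$-exact, so $-\otimes a$ is left $t$-exact.
\end{proof}

\section{Restriction to compact objects}\label{sec:main}

In this section $A\subset D$ is admissible. By a \emph{vector} of $A$ we mean a non-zero morphism $u:1\to w$ with $w\in A$. Its realization is injective, so a tensor product of vectors is a vector.

\begin{lemma}[Cramer's rule]\label{main:cramer}
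For every $f:a\to b$ in $A$ there are a vector $u:1\to w$ and a morphism $g:b\to a\otimes w$ such that
\[
	(f\otimes w)\circ g\circ f=f\otimes u:\ a\longrightarrow b\otimes w.
\]
\end{lemma}
\begin{proof}
Let $\rho$ be the rank of $rf$. If $\rho=0$ then $f=0$, and we take $u=\mathrm{id}_1$, $g=0$. Otherwise put $w=\Lambda^\rho a^\vee\otimes\Lambda^\rho b$, and let $u$ correspond to $\Lambda^\rho f$. Let $g$ be the composite
\[
	b\longrightarrow a\otimes a^\vee\otimes b\otimes\Lambda^{\rho-1}a^\vee\otimes\Lambda^{\rho-1}b\longrightarrow a\otimes\Lambda^\rho a^\vee\otimes\Lambda^\rho b .
\]
The first map is given by the coevaluation of $a$ and by $\Lambda^{\rho-1}f$, and the second by exterior multiplication.

By faithfulness we may check the identity after applying $r$. Choose a basis $(e_j)$ of $ra$ such that $rf=\sum_{i\le\rho}e_i^*\otimes f_i$. Let $e^*_{\hat\imath}$ and $f_{\hat\imath}$ be the exterior products over the indices $1,\dots,\rho$ with $i$ omitted. Then
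\[
	g(f_i)=\sum_j e_j\otimes(e_j^*\wedge e^*_{\hat\imath})\otimes(f_i\wedge f_{\hat\imath}).
\]
After applying $f$ to the first factor only the term $j=i$ survives, and it equals $f_i\otimes u$.
\end{proof}

\begin{definition}\label{main:torsion}
An object $p\in D$ is \emph{$A$-torsion} if $p\otimes u=0$ for some vector $u$ of $A$. Such an object is acyclic. We call $A$ \emph{torsion free} if every $A$-torsion object is zero. This is automatic when $r$ is conservative.
\end{definition}

\begin{lemma}\label{main:nilpotent}
Let $u:1\to w$ be a vector, let $N=\dim rw$, and choose a distinguished triangle
\[
	c\xrightarrow{\ \epsilon\ }1\xrightarrow{\ u\ }w\longrightarrow .
\]
Then $\epsilon^{\otimes N}$ factors through the projection $c^{\otimes N}\to\Sym^Nc$, and $\Sym^Nc$ is $A$-torsion.
\end{lemma}
\begin{proof}
The first claim holds because $\epsilon^{\otimes N}$ is invariant under the symmetric group. For the second, let $D_u$ be the category with the same objects as $D$ and with
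\[
	\Hom_{D_u}(x,y)=\varinjlim_m\Hom(x,y\otimes\Sym^mw).
\]
The transition maps are multiplication by $u$. Composition and tensor product of morphisms use the multiplication of $\Sym^\bullet w$. This is an additive symmetric monoidal category with a tensor functor $D\to D_u$, and $\Hom_{D_u}(x,-)$ is a homological functor on $D$.

The identity $w\to\Sym^1w$ defines a retraction of $u$ in $D_u$. The long exact sequences of the triangle therefore split, and $w\cong 1\oplus c[1]$ in $D_u$ by Yoneda's lemma. Now $\Lambda^{N+1}w=0$, and $\Lambda^N(c[1])=(\Sym^Nc)[N]$ is a summand of $\Lambda^{N+1}(1\oplus c[1])$. So the identity of $\Sym^Nc$ vanishes in $D_u$. This means that $\Sym^Nc\otimes u^m=0$ for one of the vectors $u^m:1\to\Sym^mw$.
\end{proof}

Let $A^+$ be the full subcategory of those $y\in\T$ such that, for some vector $u$ of $A$, the morphism $y\otimes u$ factors through an object of $A$. It contains $A$. The next lemma is the heart of the argument.

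\begin{lemma}[Descent]\label{main:descent}
Assume that $A$ is torsion free. Then every object of $A^+$ is compact and lies in the heart of $t_A$, and $A^+$ is admissible.
\end{lemma}
\begin{proof}
Let $u:1\to w$ be a vector. By \ref{main:nilpotent} we have $\epsilon^{\otimes N}=0$. We first show that, both in $\T$ and in the Verdier quotient $\T/D$,
\begin{equation}\label{eq:cancel}
	z\otimes u=0\quad\Longrightarrow\quad z=0 .
\end{equation}
Tensoring with an object of $D$ is a triangulated endofunctor of either category. If $z\otimes u=0$, then $z\otimes\epsilon$ is a split epimorphism. So is each $z\otimes\epsilon\otimes c^{\otimes j}$, and hence so is their composite $z\otimes\epsilon^{\otimes N}$. This composite is zero, so $z=0$.

Now suppose that $y\otimes u$ factors through $a\in A$.

(Compactness) The morphism $y\otimes u$ vanishes in $\T/D$. By \eqref{eq:cancel} so does $y$. Thus $y\in D$, as $D$ is thick.

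(Heart) Since $-\otimes w$ is $t$-exact for $t_A$, we have $(\tau_{>0}y)\otimes u=\tau_{>0}(y\otimes u)$. This factors through $\tau_{>0}a=0$. So $\tau_{>0}y=0$ by \eqref{eq:cancel}. In the same way $\tau_{<0}y=0$.

(Detection) The map $r(y\otimes u)$ is injective and factors through $ra$, so $y$ has cohomology only in degree $0$. We have $\Hom(1,y[i])=0$ for $i<0$, because $1$ and $y$ are in the heart. Let $\alpha:1\to y$ satisfy $r\alpha=0$. Its composite to $a$ vanishes, so $(y\otimes u)\circ\alpha=0$. Let $z$ be the image of $\alpha$ in the heart. Then $1\to z$ is an epimorphism and $z\otimes w\to y\otimes w$ is a monomorphism. Hence $z\otimes u=0$, so $z=0$ and $\alpha=0$.

(Stability) Stability under summands is clear. For sums and tensor products use the tensor product of the two vectors. Finally, the transpose $y^\vee\otimes w^\vee\to y^\vee$ of $y\otimes u$ factors through $a^\vee$. Its adjoint, which is $y^\vee\otimes u$, therefore factors through $a^\vee\otimes w$.
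\end{proof}

\begin{proposition}\label{main:closed}
Assume that $A$ is torsion free, is stable under extensions, generates $D$, and satisfies $A^+=A$. Then $r$ defines a $t$-structure on $D$. It is the restriction of $t_A$, and its heart is $A$.
\end{proposition}
\begin{proof}
Let $f:a\to b$ be a morphism in $A$. Let $\iota:x\to a$ and $\pi:b\to y$ be its kernel and cokernel in the heart of $t_A$. With $u$ and $g$ as in \ref{main:cramer}, put
\[
	s=b\otimes u-(f\otimes w)\circ g:\ b\to b\otimes w,\qquad t=a\otimes u-g\circ f:\ a\to a\otimes w .
\]
Then $s\circ f=0$ and $(f\otimes w)\circ t=0$.

The first identity gives $s=\bar s\circ\pi$ with $\bar s:y\to b\otimes w$. We have
\[
	(\pi\otimes w)\circ\bar s\circ\pi=(\pi\otimes w)\circ(b\otimes u)=(y\otimes u)\circ\pi .
\]
Since $\pi$ is an epimorphism, $y\otimes u$ factors through $b\otimes w$. Similarly, as $-\otimes w$ is exact, the second identity gives $t=(\iota\otimes w)\circ\bar t$ with $\bar t:a\to x\otimes w$, and $\bar t\circ\iota=x\otimes u$. Hence $x$ and $y$ lie in $A^+=A$.

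So $A$ is stable under kernels, cokernels and extensions in the heart. The $t_A$-bounded objects whose cohomology objects lie in $A$ therefore form a thick subcategory. It is contained in $D$ and contains $A$, so it is $D$. Thus $t_A$ restricts to a bounded $t$-structure on $D$ with heart $A$. The functor $r$ is $t$-exact and is faithful on the heart, so this is the $t$-structure defined by $r$.
\end{proof}

It remains to remove the torsion.

\begin{lemma}[Localization]\label{main:localization}
The $A$-torsion objects form a thick tensor ideal $I$ of $D$, and the objects of $A$ are detected in $D/I$.
\end{lemma}
\begin{proof}
Let $p'\to p\to p''\to$ be a triangle with $p'\otimes u'=0$ and $p''\otimes u''=0$, where $u''$ has target $w''$. Then $p\otimes u''$ factors through $p'\otimes w''$, so $p\otimes u''\otimes u'=0$. Stability under shifts, summands and tensoring with $D$ is clear.

Let $b\in A$ and $j\ge 0$. We must show that a morphism $\alpha:b[j]\to 1$ of $D/I$ with $r\alpha=0$ is zero. It is represented by a diagram $b[j]\to\Cone(\pi)\leftarrow 1$, where $\pi:p\to 1$ and $p\otimes u=0$ for some vector $u$. We use the notation of \ref{main:nilpotent}. The map $p\otimes\epsilon^{\otimes N}$ has a section $\sigma$, and
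\[
	\pi=\pi\circ(p\otimes\epsilon^{\otimes N})\circ\sigma=\epsilon^{\otimes N}\circ(\pi\otimes c^{\otimes N})\circ\sigma .
\]
So $\pi$ factors through $\Sym^Nc\to 1$. Let $x$ be the cone of this last map. Since $\Sym^Nc\in I$, the morphism $\alpha$ is also represented by a diagram $b[j]\xrightarrow{\beta}x\leftarrow 1$, and $r\beta=0$.

The object $x$ is a summand of $\Cone(\epsilon^{\otimes N})$, which is an iterated extension of the objects $w\otimes c^{\otimes m}$ with $0\le m<N$. Also $c$ is an extension of $1$ by $w[-1]$. By \ref{pre:detected}, $b^\vee\otimes x$ is detected. Hence $\beta=0$.
\end{proof}

\begin{theorem}\label{main:theorem}
Assume that $D$ is generated by an admissible subcategory. Then $r$ defines a $t$-structure on $\overline D$. In particular, if $r$ is conservative, it defines a $t$-structure on $D$.
\end{theorem}
\begin{proof}
Let $A_0$ be the given subcategory. Consider the thick tensor ideals $J$ of acyclic objects such that the objects of $A_0$ are detected in $D/J$. The zero ideal is one of them. So is the union of a chain of them, because a morphism in the quotient by the union comes from the quotient by one member. By Zorn's lemma we can choose $J$ maximal. Again by Zorn's lemma, choose a maximal admissible subcategory $A\subset D_J$ containing the image of $A_0$.

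By \ref{main:localization}, the objects of $A_0$ remain detected in the quotient of $D_J$ by the $A$-torsion objects. By \ref{pre:standard}(iii) and the maximality of $J$, it follows that $A$ is torsion free. By the maximality of $A$, together with \ref{pre:detected} and \ref{main:descent}, $A$ is stable under extensions and $A^+=A$. So $r$ defines a $t$-structure on $D_J$ by \ref{main:closed}. In particular $r$ is conservative on $D_J$, which means that $D_J=\overline D$.
\end{proof}

\section{Review of motives}\label{sec:motives}

\begin{para}\label{mot:facts}
We write $\bDM(S)$ for the category of Beilinson motives over $S$, and $DM(S)$ for its compact objects. We use the following properties, for which see \cite{CD19}.
\begin{enumerate}[i.]
	\item The categories $DM(S)$ have the six operations, and satisfy localization, purity and continuity. They are invariant under purely inseparable field extensions.
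	\item For a field $k$, the category $\T=\bDM(k)$ is as in \ref{pre:setting}. It is the homotopy category of a presentable stable symmetric monoidal $\infty$-category.
	\item For $p:X\to\Spec k$ put $h(X)=p_*1$ and $h_c(X)=p_!1$. Both satisfy the K\"unneth formula, and $h(U)^\vee=h_c(U)(d)[2d]$ for $U$ smooth of dimension $d$. If $k$ is perfect, the objects $h(X)(n)$ with $X$ smooth projective generate $DM(k)$, and Chow motives form a full subcategory.
\end{enumerate}
For $S$ separated of finite type over $\Z[1/\ell]$, or over a field in which $\ell$ is invertible, there is an $\ell$-adic realization $r_S:DM(S)\to D^b_c(S,\Q_\ell)$. It commutes with the six operations \cite{Ayo14a}, \cite[\S 7.2]{CD16}. Over a field, $r$ denotes its geometric stalk. Varieties are assumed equidimensional but not connected.
\end{para}

\begin{lemma}\label{mot:fields}
Let $F$ be a field.
\begin{enumerate}[i.]
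	\item For any extension $F'/F$, the functor $DM(F)\to DM(F')$ is faithful.
	\item For $M\in DM(F)$, multiplication by the class $\{t\}:1\to 1(1)[1]$ of a variable $t$ is an injection $\Hom_F(1,M)\to\Hom_{F(t)}(1,M(1)[1])$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) we may assume that both fields are perfect. By continuity, a morphism which vanishes over $F'$ vanishes over a non-empty $F$-variety, and hence over a finite separable extension of $F$. The trace shows that it is zero. In (ii) the residue at $t=0$ is a left inverse, up to sign.
\end{proof}

\begin{para}\label{mot:affine}
From now on $k$ is perfect. Let $P\subset DM(k)$ be the closure, under extensions and summands, of the objects $h_c(U)(n)[\dim U]$ with $U$ smooth affine and $n\in\Z$. Its dual $P^\vee$ is the closure of the objects $h(U)(n)[\dim U]$. Both are stable under tensor products. By Artin's theorem, $H^i(M)=0$ for $M\in P$ and $i<0$. Put
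\[
	A_\aff=P\cap P^\vee .
\]
This category contains $1$ and is stable under sums, summands, tensor products and duals. Its objects have cohomology only in degree $0$.

For $U$ smooth of dimension $d$, motivic homology is given by
\[
	H_i(U,\Q(n))=\Hom(h(U)(n)[i],1)=\Hom(1,h_c(U)(d-n)[2d-i]).
\]
So affine vanishing says that the generators of $P$ are detected. By \ref{pre:detected} it implies that $A_\aff$ is admissible.
\end{para}

\begin{lemma}\label{mot:pairs}
Let $X$ be smooth projective of dimension $d$, and let $Y,Z\subset X$ be smooth ample divisors meeting transversally. Define $E$ by the triangle
\[
	E[-d]\longrightarrow h(X\setminus Y)\longrightarrow h(Z\setminus Y)\longrightarrow .
\]
Then $E\in A_\aff$.
\end{lemma}
\begin{proof}
By definition $E$ is an extension of $h(X\setminus Y)[d]$ by $h(Z\setminus Y)[d-1]$, so $E\in P^\vee$. Let $i:Y\to X$, $j:X\setminus Y\to X$ and $j':X\setminus Z\to X$ be the inclusions. By transversality, the restriction of $j_*1$ to $Z$ is the direct image of the unit on $Z\setminus Y$. Hence $E[-d]=p_*j'_!j'^*j_*1$. Apply $p_*j'_!j'^*$ to the purity triangle $i_*1(-1)[-2]\to 1\to j_*1\to$. This exhibits $E$ as an extension of $h_c(Y\setminus Z)(-1)[d-1]$ by $h_c(X\setminus Z)[d]$. So $E\in P$.
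\end{proof}

\begin{lemma}\label{mot:cells}
Let $X$ be smooth projective. If $k$ is finite, replace $X$ by $X_{k'}$ for a suitable finite extension $k'$. Then there are motives $M_{-1}=0,M_0,\dots,M_m=h(X)$ and distinguished triangles
\[
	a_i[-i]\longrightarrow M_i\longrightarrow M_{i-1}\longrightarrow\qquad\text{with }a_i\in A_\aff .
\]
In particular $A_\aff$ generates $DM(k)$.
\end{lemma}
\begin{proof}
Embed $X$ in $\mathbb P^N$ with $N\ge 1$. Let $Y\subset X\times\check{\mathbb P}^N$ be the incidence divisor. It is smooth and ample. Its complement is an affine space bundle over $X$, and so has motive $h(X)$. By Bertini's theorem there is a chain of smooth hyperplane sections
\[
	X\times\check{\mathbb P}^N=X_m\supset X_{m-1}\supset\dots\supset X_0\supset X_{-1}=\emptyset,\qquad \dim X_i=i,
\]
all transversal to $Y$. Put $M_i=h(X_i\setminus Y)$ and apply \ref{mot:pairs}. For the last claim, note that $h(X)$ is a summand of $h(X_{k'})$ and that $A_\aff$ is stable under Tate twists.
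\end{proof}

\section{Applications}\label{sec:applications}
\numberwithin{theorem}{subsection}

\subsection{The motivic $t$-structure modulo acyclic motives}\label{sec:modacyclic}
Let $\overline{DM}(k)$ be the idempotent completion of the quotient of $DM(k)$ by the acyclic motives.

\begin{theorem}\label{app:modacyclic}
Assume affine vanishing over $k$. Then $r$ defines a $t$-structure on $\overline{DM}(k)$, and its heart is a Tannakian category.
\end{theorem}
\begin{proof}
The category $A_\aff$ is admissible by \ref{mot:affine} and generates $DM(k)$ by \ref{mot:cells}. So \ref{main:theorem} applies. The heart is a rigid abelian tensor category on which $r$ is exact and faithful. A non-zero endomorphism of $1$ becomes invertible under $r$, so $\End(1)$ is a field.
\end{proof}

For $k\subset\C$, let $B:\bDM(k)\to D(\Q)$ be the Betti realization and $B_*$ its right adjoint. Ayoub conjectured that the motivic Hopf algebra $BB_*\Q$ is concentrated in degree zero. He proved that it has no cohomology in positive degrees \cite[Corollaire 2.105]{Ayo14b}.

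\begin{corollary}
Affine vanishing over $k\subset\C$ implies that $BB_*\Q$ is concentrated in degree zero.
\end{corollary}
\begin{proof}
The functor $B$ factors through the quotient of $\bDM(k)$ by the localizing subcategory generated by the compact acyclic motives. Passing to this quotient does not change $BB_*\Q$. There, for $x$ compact, $\Hom(\tau_{<0}x,B_*\Q)=0$ by adjunction. So every map $x\to B_*\Q$ factors through $\tau_{\ge 0}x$. By \ref{pre:standard}(ii), $H^i(BB_*\Q)=0$ for $i<0$.
\end{proof}

\subsection{The standard conjectures}\label{sec:standard}
In this subsection $k$ has characteristic zero, and we assume affine vanishing over $k$. Morphisms in $\overline{DM}(k)$ need not come from algebraic cycles, so the argument of \cite[\S 1]{Bei12} does not apply to \ref{app:modacyclic}. We compare $r$ with numerical motives instead.

\begin{para}
The weight complex functor of \cite{Bon10}, from $DM(k)$ to the bounded homotopy category of Chow motives, is a tensor triangulated functor \cite{Aok}. The category of numerical motives is abelian and semisimple \cite{Jan}. Let $\nu^i(M)$ be the $i$-th cohomology object of the weight complex of $M$ in this category. For a Chow motive $M$, the object $\nu^0(M)$ is its numerical motive and the other $\nu^i(M)$ vanish.

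Every numerical motive is killed by a Schur functor, since this is true for homological motives. By Deligne's theorem \cite[\S 2]{Del02} there is a faithful exact tensor functor $\omega$ from numerical motives to super vector spaces over a field of characteristic zero. With $\Pi$ denoting change of parity, put
\[
	F(M)=\bigoplus_i\Pi^i\omega(\nu^iM).
\]
This is a homological tensor functor on $DM(k)$.

An object $a\in A_\aff$ is killed by an exterior power, so $F(a)$ is purely even. By \ref{mot:cells}, for $X$ smooth projective, each simple summand of $\nu^0h(X)$ occurs in some $\nu^j(a_i)$. Its image under $\omega$ therefore has a single parity. So we have a decomposition by parity
\[
	\nu^0h(X)=\bigoplus_{\delta\in\Z/2}N^\delta(X).
\]
We write $H^{[\delta]}(X)$ for the sum of the $H^j(X_{\bar k},\Q_\ell)$ with $j\equiv\delta$ modulo $2$.
\end{para}

\begin{lemma}\label{app:size}
For $X$ smooth projective and $\delta\in\Z/2$, we have $\dim\omega N^\delta(X)\ge\dim H^{[\delta]}(X)$.
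\end{lemma}
\begin{proof}
We claim that for every partition $\lambda$,
\begin{equation}\label{eq:schur}
	S_\lambda(rh(X))\ne 0\quad\Longrightarrow\quad S_\lambda(Fh(X))\ne 0 .
\end{equation}
A super vector space of dimension $p|q$ is killed by $S_\lambda$ exactly when $\lambda$ contains the box $(p+1,q+1)$ \cite[1.9]{Del02}. So the lemma follows from \eqref{eq:schur}, applied to the smallest rectangle $\lambda$ which kills $Fh(X)$.

Take $M_i$ and $a_i$ as in \ref{mot:cells}. Let $\partial_i:M_i\to a_{i+1}[-i]$ be the connecting map and $d_i:a_i\to a_{i+1}$ the map it induces. Put $e_i=\dim ra_i$ and let $\rho_i$ be the rank of $rd_i$. The complex $(ra_\bullet,rd_\bullet)$ computes the cohomology of $X$, so $b_i(X)=e_i-\rho_i-\rho_{i-1}$. By faithfulness on $A_\aff$,
\[
	\Lambda^{e_i+1}a_i=0,\qquad\Lambda^{\rho_i+1}d_i=0 .
\]

\emph{The frame algebra.} Let $G=\prod_i GL_{e_i}$ over $\Q$. The object $a_i$ has dimension $e_i$ and is killed by $\Lambda^{e_i+1}$. By the two fundamental theorems of invariant theory, there is a tensor functor from representations of $G$ to $A_\aff$ taking the standard representations to the $a_i$ (compare \cite{OS05}). Let $R$ be the image of the regular representation $\mathcal O(G)$, a commutative algebra in $\mathrm{Ind}(A_\aff)$. It is a direct sum of objects of $A_\aff$, one of which is $1$, and $a_i\otimes R\cong R^{e_i}$ as $R$-modules.

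There are no negative extensions between objects of $A_\aff$. Hence $A_\aff$ is a full symmetric monoidal subcategory of the $\infty$-category of motives, and $R$ is a commutative algebra there. The endomorphism ring spectrum $\mathcal E$ of the $R$-module $R$ has no cohomology in negative degrees. Its connective cover is therefore the ordinary ring $R_0=\Hom(1,R)$. We obtain an exact tensor functor
\[
	\Phi:\Perf(R_0)\longrightarrow\mathrm{Mod}_R(\bDM(k)).
\]

\emph{The complex.} We construct by induction complexes $K_i=[R_0^{e_0}\to\dots\to R_0^{e_i}]$, in degrees $0$ to $i$, with $\Phi K_i\cong M_i\otimes R$. We require the inclusion of the top term to correspond to $a_i[-i]\to M_i$. The cone of $R_0\to\mathcal E$ lies in degrees $\ge 1$. So the cone of $R\Hom(K_i,R_0)\to R\Hom(\Phi K_i,R)$ lies in degrees $\ge 1-i$. It follows that $\partial_i\otimes R$ is the image under $\Phi$ of a map $K_i\to R_0^{e_{i+1}}[-i]$. We let $K_{i+1}$ be its fibre.

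Put $K=K_m$, so that $\Phi K\cong h(X)\otimes R$. Up to sign, the differentials of $K$ are the matrices of the $d_i\otimes R$. Their minors of size $\rho_i+1$ vanish. Hence for every residue field $\kappa$ of $R_0$,
\[
	\dim H^i(K\otimes\kappa)\ge e_i-\rho_i-\rho_{i-1}=b_i(X).
\]

\emph{Conclusion.} Suppose that $S_\lambda(rh(X))\ne0$. By the last inequality the support of $S_\lambda K$ is all of $\Spec R_0$. A perfect complex with full support generates $\Perf(R_0)$ as a thick subcategory \cite[3.15]{Tho}. So $R$ lies in the thick subcategory of $\bDM(k)$ generated by $S_\lambda h(X)\otimes R$. Extend $F$ to $\bDM(k)$ by \ref{pre:standard}(ii). If $F$ killed $S_\lambda h(X)$, it would kill $S_\lambda h(X)\otimes R$, hence $R$, and hence its summand $1$. This is absurd, which proves \eqref{eq:schur}.
\end{proof}

\begin{lemma}\label{app:invertible}
Let $\phi\in\End h(X)$ be numerically equal to the projector onto $N^\delta(X)$. Then $\phi$ acts invertibly on $H^{[\delta]}(X)$.
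\end{lemma}
\begin{proof}
The trace of $\phi^m$ can be computed with $r$ or with $F$. So for all $m\ge1$,
\[
	\mathrm{tr}\big(\phi^m\mid H^{[\delta]}(X)\big)-\mathrm{tr}\big(\phi^m\mid H^{[\delta+1]}(X)\big)=\dim\omega N^\delta(X).
\]
Hence the eigenvalue $1$ has multiplicity at least $\dim\omega N^\delta(X)$ on $H^{[\delta]}(X)$. By \ref{app:size}, $\phi$ is unipotent on this space.
\end{proof}

\begin{theorem}\label{app:standard}
Let $k$ have characteristic zero, and assume affine vanishing over $k$. Then the standard conjectures hold for all smooth projective varieties over $k$.
\end{theorem}
\begin{proof}
In characteristic zero it is enough to prove the conjecture of Lefschetz type \cite{Kle}. We use induction on $d=\dim X$, the case $d=0$ being trivial. Choose hyperplane sections $Y,Z$ and define $E$ as in \ref{mot:pairs}. We write $H^j(X)$ for $H^j(X_{\bar k},\Q_\ell)$.

The space $F(E[-d])$ has parity $d$. So the restriction map
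\[
	\nu^0h(X\setminus Y)\longrightarrow\nu^0h(Z\setminus Y)
\]
is injective in parity $d-1$ and surjective in parity $d$. Its source and target are the numerical cokernels of the Gysin maps
\[
	h(Y)(-1)[-2]\to h(X),\qquad \gamma:h(Y\cap Z)(-1)[-2]\to h(Z).
\]
We claim that for every $j<d$ there is a surjection, induced by algebraic correspondences,
\[
	\Gamma:V=H^{j-2}(Y)(-1)\oplus H^j(Z)\longrightarrow H^j(X).
\]

\emph{Case $j\equiv d-1$.} By injectivity and semisimplicity, the projector onto $N^{d-1}(X)$ factors numerically through $h(Y)(-1)[-2]\oplus h(Z)$. Lift the two factors to Chow motives. By \ref{app:invertible} their composite is invertible on $H^j(X)$. So the second factor is the required $\Gamma$.

\emph{Case $j\equiv d$.} Let $\iota:Z\to X$ be the inclusion. By surjectivity and semisimplicity, there are correspondences $\alpha:h(Z)\to h(X)$ and $\beta:h(Z)\to h(Y\cap Z)(-1)[-2]$ such that $\iota^*\alpha+\gamma\beta$ is numerically the projector onto $N^d(Z)$. By \ref{app:invertible} it is invertible on $H^j(Z)$. Since $j\le d-2$, the restrictions $H^j(X)\to H^j(Z)$ and $H^{j-2}(X)\to H^{j-2}(Y\cap Z)$ are bijective. Hence
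\[
	H^j(X)=\alpha\big(H^j(Z)\big)+[Y]\cdot H^{j-2}(X).
\]
The last term lies in the image of the Gysin map from $Y$. This proves the claim.

We finish by the usual argument with polarizations (compare \cite[2.3]{Bei12}). All the data are defined over a subfield of $\C$, so we may use Betti cohomology. We omit Tate twists. The Lefschetz conjecture holds for $Y$ and $Z$, so there is an algebraic isomorphism $\theta:V^\vee\to V$ which polarizes $V^\vee$. The transpose $\Gamma^t:H^{2d-j}(X)\to V^\vee$ is injective, and a polarization is non-degenerate on every Hodge substructure. Therefore $\Gamma\theta\Gamma^t:H^{2d-j}(X)\to H^j(X)$ is an algebraic isomorphism. The existence of such isomorphisms for all $j<d$ is equivalent to the Lefschetz conjecture for $X$ \cite[Theorem 4-1]{Kle}.
\end{proof}

\subsection{Criteria for the motivic $t$-structure}\label{sec:criteria}
Let $\T=\bDM(k)$ and let $(\T^{\le0},\T^{>0})$ be the $t$-structure $t_\aff$. Then $\T^{\le 0}$ is stable under tensor products. By Artin's theorem and \ref{pre:standard}(ii), its compact objects have no cohomology in positive degrees. Put
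\[
	C=\{a\in DM(k)\mid a\in\T^{\le0}\text{ and }a^\vee\in\T^{\le 0}\}.
\]
This category contains $A_\aff$, and it is stable under tensor products, duals, extensions and summands. Its objects have cohomology only in degree $0$.

\begin{lemma}\label{app:C}
Assume that $C$ is admissible and torsion free. Then the motivic $t$-structure exists on $DM(k)$ and is the restriction of $t_\aff$. Moreover $1$ is a simple object of the heart of $t_\aff$.
\end{lemma}
\begin{proof}
By \ref{main:descent}, $C^+$ consists of compact objects, is stable under duals, and lies in the negative part of $t_C$. That negative part is contained in $\T^{\le0}$. So $C^+=C$. By \ref{main:closed} the motivic $t$-structure exists, has heart $C$, and is the restriction of $t_C$. The generators of $t_\aff$ lie in its negative part, so $t_C=t_\aff$.

Let $z\subset 1$ be a non-zero subobject in the heart. As $z\notin\T^{>0}$, there is a non-zero map $a\to z$ with $a\in C$. The composite $a\to 1$ is non-zero, so its realization is surjective and its fibre lies in $C$. It is therefore an epimorphism, and $z=1$.
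\end{proof}

\begin{theorem}\label{app:criteria}
Let $k$ be a perfect field with prime field $k_0$, and let $\Omega$ be a field of infinite transcendence degree over $k_0$. The following are equivalent.
\begin{enumerate}[(a)]
	\item The motivic $t$-structure exists on $DM(k)$.
	\item Every $M\in DM(k)$ with $H^i(M)=0$ for $i<0$ is detected.
	\item The functor $r$ is conservative on $DM(k)$, and affine vanishing holds over $k$.
	\item The unit $1$ is a simple object of the heart of $t_\aff$.
	\item The functor $r$ is faithful on the objects of $DM(\Omega)$ with cohomology only in degree $0$.
\end{enumerate}
They depend only on the characteristic of $k$, and not on $\ell$. When they hold, the motivic $t$-structure is the restriction of $t_\aff$.
\end{theorem}
\begin{proof}
(a)$\Rightarrow$(b). For such $M$ we have $\Hom(1,M[i])=0$ for $i<0$, and $\Hom(1,M)=\Hom(1,\tau_{\le0}M)$. The object $\tau_{\le 0}M$ lies in the heart, where $r$ is faithful.

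(b)$\Rightarrow$(c). Affine vanishing is a special case of (b). If $p$ is acyclic then $p^\vee\otimes p$ is detected, so $\End(p)=0$.

(c)$\Rightarrow$(a). This is \ref{app:modacyclic}, since now $\overline{DM}(k)=DM(k)$.

(a)$\Rightarrow$(d). By (b) the category $C$ is admissible, and by conservativity it is torsion free. Apply \ref{app:C}, which also gives the last claim of the theorem.

(d)$\Rightarrow$(a). We check the hypotheses of \ref{app:C}. Let $a\in C$. Since $1$ is in the heart, $\Hom(a[j],1)=0$ for $j>0$. Let $\alpha:a\to1$ be non-zero. The induced map $\tau_{\ge0}a\to1$ is non-zero, so it is an epimorphism in the heart. Therefore
\begin{equation}\label{eq:cone}
	\Cone(\alpha)\in\T^{\le-1}.
\end{equation}
In particular $H^0(\Cone(\alpha))=0$, so $r\alpha\ne0$. Thus $a^\vee$ is detected, and $C$ is admissible.

Now let $p\otimes u=0$ for a vector $u$ of $C$, and let $c$ be the fibre of $u$. By \eqref{eq:cone}, $c^\vee=\Cone(u^\vee)$ lies in $\T^{\le-1}$. For every $m$, the object $p$ is a summand of $p\otimes c^{\otimes m}$. So $p\otimes p^\vee$ is a summand of $p\otimes p^\vee\otimes(c^\vee)^{\otimes m}$. Compact objects are bounded above for $t_\aff$, because $A_\aff$ generates $DM(k)$. Taking $m$ large we get $p\otimes p^\vee\in\T^{\le-1}$. Hence $\End(p)=\Hom(p\otimes p^\vee,1)=0$, and $C$ is torsion free.

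\emph{Independence of the field.} Condition (b) makes sense over any field $K\supset k_0$. If it holds over $K$, then it holds over $k_0$ by \ref{mot:fields}(i). Conversely, assume it over $k_0$. Let $M\in DM(K)$ have no negative cohomology, and let $\alpha:1\to M[i]$ satisfy $i\le0$ and $r\alpha=0$.

By continuity, $M$ and $\alpha$ come from $M_S$ and $\alpha_S$ over an integral $k_0$-variety $q:S\to\Spec k_0$, with $\Spec K\to S$ dominant. After shrinking $S$, the cohomology sheaves $\mathcal H^j$ of $r_SM_S$ are lisse. They then vanish for $j<0$. So $q_*M_S$ has no negative cohomology and is detected, and $H^0(q_*M_S)=H^0(S_{\bar k_0},\mathcal H^0)$. The adjoint $1\to q_*M_S[i]$ of $\alpha_S$ has zero realization. This is clear for $i<0$. For $i=0$ its realization comes from a section of $\mathcal H^0$ over $S$ which vanishes at the geometric generic point. Hence $\alpha_S=0$, and (b) holds over $K$.

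(b)$\Rightarrow$(e). Condition (b) holds over $\Omega$. Apply it to $M^\vee\otimes M'$, for $M$ and $M'$ with cohomology in degree $0$.

(e)$\Rightarrow$(a). We may take $k=k_0$. An acyclic motive vanishes over $\Omega$ by (e), so $r$ is conservative by \ref{mot:fields}(i). Let $a\in A_\aff$, and let $\alpha:1\to a[-j]$ satisfy $j\ge0$ and $r\alpha=0$. Choose algebraically independent $t_1,\dots,t_j\in\Omega$. The product
\[
	\alpha\cdot\{t_1\}\cdots\{t_j\}:1\longrightarrow a(j)
\]
has zero realization, so it vanishes over $\Omega$ by (e). By \ref{mot:fields} it vanishes over $k_0(t_1,\dots,t_j)$, and $\alpha=0$. Thus $A_\aff$ is admissible, and \ref{main:theorem} gives (a).

Finally, condition (d) does not involve $\ell$.
\end{proof}

\begin{corollary}
Suppose that the motivic $t$-structure exists over one field of characteristic $p>0$ and for one prime $\ell\ne p$. Then for every variety $X$ over an algebraically closed field of characteristic $p$, the dimensions of $H^i(X,\Q_{\ell'})$ and $H^i_c(X,\Q_{\ell'})$ do not depend on $\ell'\ne p$.
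\end{corollary}
\begin{proof}
They are the categorical dimensions of the cohomology objects of $h(X)$ and $h_c(X)$ for $t_\aff$.
\end{proof}

\begin{remark}
In characteristic zero, independence of $\ell$ follows from the comparison with Betti cohomology, and \cite[1.6]{Bei12} gives another description of the motivic $t$-structure which involves no realization. In positive characteristic, independence of $\ell$ was deduced from further conjectures in \cite[\S 4.1]{Bon15}.
\end{remark}

\subsection{The motivic $t$-structure over a base}\label{sec:base}
The passage from all fields to a base is due to Bondarko \cite[Theorem 3.1.4]{Bon15}, who treats the perverse $t$-structure. By \ref{app:criteria} only the prime fields are needed. We give the short proof by punctual gluing for the standard $t$-structure.

\begin{theorem}\label{app:base}
Let $S$ be separated of finite type over $\Z[1/\ell]$, or over a field in which $\ell$ is invertible. Assume that the conditions of \ref{app:criteria} hold over the prime field of each residue characteristic of $S$. Then $DM(S)$ has a bounded $t$-structure for which $r_S$ is conservative and $t$-exact, where $D^b_c(S,\Q_\ell)$ has its standard $t$-structure.
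\end{theorem}
\begin{proof}
By \ref{app:criteria}, the motivic $t$-structure exists on $DM(x)$ for every point $x$ of $S$. For a subscheme $U\subset S$, let $D^{\le}(U)$ consist of the $M$ with $\delta^*M\in DM(y)^{\le0}$ for all points $\delta:y\to U$. Let $D^>(U)$ consist of the $M$ with $\delta^!M\in DM(y)^{>0}$ for all such points. By \cite[Theorem 3.7]{Vai}, the pair $(D^{\le}(S),D^>(S))$ is a $t$-structure provided the following holds. For each $x$, every object of $DM(x)^{\le0}$ (resp.\ $DM(x)^{>0}$) extends to an object of $D^{\le}(U)$ (resp.\ $D^>(U)$), for some dense open $U$ in the closure of $x$.

Given such an object, extend it by continuity to $M\in DM(U)$. Shrink $U$ so that it is regular and $r_UM$ has lisse cohomology sheaves. These sheaves lie in degrees $\le0$ (resp.\ $>0$), and so does the cohomology of each $\delta^*M$. If $y$ has codimension $c$ in $U$, absolute purity gives $r(\delta^!M)\cong r(\delta^*M)(-c)[-2c]$. So $M$ lies in $D^{\le}(U)$ (resp.\ $D^>(U)$), as required.

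The standard $t$-structure on $D^b_c(S,\Q_\ell)$ has the same description by points. Hence the glued $t$-structure is its inverse image under $r_S$, which gives the remaining claims.
\end{proof}

\begin{corollary}\label{app:faithful}
Suppose that the Nori realization, the Hodge realization or the $\ell$-adic realization $r_{\Spec\Q}$ is faithful on $DM(\Q)$. Then for every variety $S$ over a field of characteristic zero, the Nori realization is an equivalence from $DM(S)$ to the bounded derived category of perverse Nori motives on $S$.
\end{corollary}
\begin{proof}
Each of the three target categories has a bounded $t$-structure on whose heart the underlying vector space is an exact faithful functor. So faithfulness gives \ref{app:criteria}(b) over $\Q$. The motivic $t$-structure therefore exists over all fields of characteristic zero. Under this hypothesis the equivalence is a theorem of Tubach \cite[Theorem 4.22]{Tub}.
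\end{proof}

\end{document}
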